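# On $q$-analogues of the real semisimple Lie groups with a compact Cartan subgroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real semisimple Lie algebra with a compact Cartan subalgebra and every $0<q<1$ we construct a von Neumann algebra with a comultiplication and a two-sided Haar weight, to which the quantized coordinate functions of the real group are affiliated. In general the result is a quantum groupoid over a finite set. For the Lorentz groups $SO(2n,1)$, in particular for the de Sitter group, we get a locally compact quantum group. The case $n=1$ is the quantum group of Koelink and Kustermans. Invariance of the Haar weight comes from dual orthogonality relations, which take over the role of the $q$-Hankel orthogonality for the quantum group of plane motions.

## 1. Introduction

The $q$-Bessel function
$$J_\nu(z;q^2):=z^\nu\,\frac{(q^{2\nu+2};q^2)_\infty}{(q^2;q^2)_\infty}\,{}_1\phi_1(0;q^{2\nu+2};q^2,q^2z^2)$$
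satisfies, for $\nu>-1$, the orthogonality relations
$$\sum_{k\in\mathbb Z}q^{2k+m+n}J_\nu(q^{k+m};q^2)\,J_\nu(q^{k+n};q^2)=\delta_{mn}\tag{1.1}$$
of Koornwinder and Swarttouw [14]. These originate in the work of Vaksman and Korogodskiĭ [23], where they are the Schur relations for the Haar functional on the quantum group of plane motions. One would like to have such harmonic analysis on $q$-analogues of the non-compact semisimple groups. The first obstacle is the existence of these quantum groups.

In the definition of Kustermans and Vaes [16], a *locally compact quantum group* is a von Neumann algebra $M$ with a coassociative normal unital $*$-homomorphism $\Delta\colon M\to M\bar\otimes M$ and with left and right invariant normal semifinite faithful weights. Complex semisimple groups can be quantized in this sense by a double construction (cf. [19]). For real groups the Hopf $*$-algebras have long been known [22], but their generators are unbounded, and Woronowicz [24] showed that already for $SU(1,1)$ the comultiplication cannot be realized on Hilbert space. Following a proposal of Korogodsky [15], Koelink and Kustermans [13] succeeded with the normalizer of $SU(1,1)$ in $SL(2,\mathbb C)$. As far as we know, this has remained the only example, for real $q$, attached to a non-compact simple group without complex structure. Quantizations of a different kind are the coideal doubles of [5] and, for $|q|=1$, the totally positive part of $SL(N,\mathbb R)$ in [9].

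Here we treat all real forms with a compact Cartan subgroup. Let $G$ be a simply connected complex semisimple group with compact form $\{g\mid g^*g=1\}$, let $T$ be a maximal torus of this compact form, and let $W$ be the Weyl group. Take $x_0\in T$ with $x_0^2$ central and put
$$\mathcal X:=Wx_0,\qquad G_{xy}:=\{g\in G\mid g^*xg=y\}\quad(x,y\in\mathcal X).\tag{1.2}$$
The sets $G_{xy}$ form a groupoid over $\mathcal X$. The groups $G_{xx}$ are mutually conjugate real forms of $G$, and every real form with a compact Cartan subgroup arises in this way. Let $\mathcal O_q(G_{xy})$ be the quantized coordinate algebra of $G$, spanned by the entries of matrices $t$ attached to the finite-dimensional representations, with the involution determined by
$$t^*xt=y.\tag{1.3}$$
For $x=y$ this is the usual Hopf $*$-algebra of the real form.

Our main result is Theorem 5.3. It gives a von Neumann algebra $M$ with a coassociative comultiplication and an explicit weight which is both left and right invariant. Each $\mathcal O_q(G_{xy})$ acts faithfully by operators affiliated with $M$, and $\Delta(t_{ab})$ extends $\sum_ct_{ac}\otimes t_{cb}$. The structure is a measured quantum groupoid [10] over the finite set $\mathcal X$. For $SO(2n,1)$ the two points of $\mathcal X$ can be identified, and Theorem 6.1 gives a locally compact quantum group.

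The general strategy is due to De Commer. He showed that an action of a quantum group on a type I factor produces a new quantum group [1], and he recovered in this way the plane motion group [3] and the group of Koelink and Kustermans [2] from quantum $SU(2)$. In [4] he proposed to reach the real semisimple groups by the same route, with quantum groupoids arising from finite sums of type I factors. We carry out this proposal. The algebras $\mathcal U_x$ and $\mathcal Z$ of §2 come from [4] and [7]. In type A their bounded representations were studied in [8], and modules like our $V_x$ occur in Mudrov's quantization of conjugacy classes [17]. The semiclassical picture is in Foth and Lu [11]. What we add is the unitarity of suitable modules for all these real forms, their tensor product rule, the construction of the coordinate functions, and a direct treatment of the Haar weight.

In §2 we introduce one highest weight module for each $x\in\mathcal X$. In §3 we decompose its tensor products with representations of the compact quantum group by a computation in rank one. In §4 the coordinate functions are made to act on the multiplicity spaces. The orthogonality relations and the main theorem follow in §5, and the Lorentz groups are the subject of §6. The proof of unitarity is given in Appendix A.

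We do not treat real forms without a compact Cartan subgroup, and we do not decompose the regular representation.

## 2. The compact quantum group and some highest weight modules

Throughout, $0<q<1$. Let $\alpha_i$, $\varpi_i$, $P$, $Q$, $\rho$, $w_0$ be the simple roots, the fundamental weights, the weight and root lattices, the half sum of the positive roots and the longest element of $W$. Put $q_i:=q^{(\alpha_i,\alpha_i)/2}$. We view elements of $T$ as characters of $P$. A root $\beta$ is *compact* for $x\in\mathcal X$ if $x(\beta)=1$, and *non-compact* if $x(\beta)=-1$.

Let $\mathcal U$ be the quantized enveloping algebra (cf. [18]). It has generators $E_i,F_i,K_\omega$ ($\omega\in P$), and with $K_i:=K_{\alpha_i}$ our conventions are
$$K_\omega E_i=q^{(\omega,\alpha_i)}E_iK_\omega,\qquad[E_i,F_i]=\frac{K_i^{-1}-K_i}{q_i^{-1}-q_i},\qquad E_i^*=Y_i:=F_iK_i,\qquad K_\omega^*=K_\omega,$$
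$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.$$
Let $\mathcal O$ be the dual Hopf $*$-algebra. For each finite-dimensional unitary type 1 module $V$, taken with an orthonormal weight basis, there is a unitary matrix $u$ over $\mathcal O$. We write $u_{\mu\nu}$ for any entry with row weight $\mu$ and column weight $\nu$. If $V$ is irreducible with highest weight $\lambda$, the corner entry $u_\lambda:=u_{w_0\lambda,\lambda}$ satisfies
$$u_\lambda u_{\mu\nu}=q^{(w_0\lambda,\mu)-(\lambda,\nu)}u_{\mu\nu}u_\lambda.\tag{2.1}$$

Let $X_i$ be the $*$-representation of $\mathcal O$ on $\ell^2(\mathbb N)$, $\mathbb N=\{0,1,\dots\}$, which factors through the $i$th copy of quantum $SU(2)$ and is given there by
$$u_{11}e_m=(1-q_i^{2m})^{1/2}e_{m-1},\qquad u_{21}e_m=q_i^me_m.$$
Also let $\mathcal O$ act on $L^2(T)$ by restriction to $T$. Fix a reduced expression $w_0=s_{i_1}\cdots s_{i_N}$ and put
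$$X_0:=X_{i_1}\otimes\dots\otimes X_{i_N},\qquad\mathcal R:=X_0\otimes L^2(T).$$
We use the following results of Soibelman [21] and Reshetikhin and Yakimov [20]. Each $u_\lambda$ acts on $X_0$ as a non-zero constant times an injective positive diagonal operator. The von Neumann algebra of the compact quantum group acts faithfully and normally on $\mathcal R$. This algebra and its Haar state are
$$M_c=B(X_0)\bar\otimes L^\infty(T),\qquad h=\operatorname{Tr}(d\,\cdot)\otimes\textstyle\int_T,\qquad d=\text{const.}\,|u_\rho|^2.\tag{2.2}$$

Let $R$ be the universal $R$-matrix which acts on a tensor of weights $\mu,\nu$ as
$$q^{-(\mu,\nu)}\Bigl(1+\sum_i(q_i^{-1}-q_i)E_i\otimes F_i+\cdots\Bigr).$$
It satisfies $R\Delta=\Delta^{\rm op}R$, $(\Delta\otimes{\rm id})R=R_{13}R_{23}$, $({\rm id}\otimes\Delta)R=R_{13}R_{12}$ and $R^*=R_{21}$. Letting the first leg act on $V$ gives an invertible upper triangular matrix $L$ over $\mathcal U$. Its diagonal entries are $K_{-\mu}$, and every entry in a row of weight $\mu$ is $K_{-\mu}$ times a polynomial in the $Y_i$.

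Put $Z:=L^*L$ and let $\mathcal Z$ be the algebra generated by the entries of all the matrices $Z$. It lies in the subalgebra $\mathcal U^{\rm ev}$ generated by the $E_i$, $Y_i$ and $z_\omega:=K_{-2\omega}$. The top left entries of $Z$ show that $\mathcal Z$ contains $z_\lambda$ for dominant $\lambda$, as well as $z_{\varpi_i}E_i$ and $z_{\varpi_i}Y_i$. Hence $\mathcal U^{\rm ev}=\mathcal Z[z_\rho^{-1}]$.

Consider the adjoint action $A\triangleright z=A_{(1)}zS(A_{(2)})$. Since $R_{21}R$ commutes with $\Delta(\mathcal U)$, we have $A\triangleright Z=S(A_{(1)})ZA_{(2)}$, where $A_{(1)},A_{(2)}$ act on $V$. So the adjoint action on $\mathcal Z$ comes from a multiplicative coaction $\Gamma\colon z\mapsto z_{(0)}\otimes z_{(1)}\in\mathcal Z\otimes\mathcal O$, with
$$\Gamma(Z)=u^*Zu.\tag{2.3}$$
From $z\otimes1=\Gamma(z_{(0)})(1\otimes S(z_{(1)}))$ we get
$$\Gamma(\mathcal Z)(1\otimes\mathcal O)\ \text{ spans }\ \mathcal Z\otimes\mathcal O.\tag{2.4}$$

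For $z\in\mathcal Z$ put $\theta(z):=L^{-1}zL$. This is the result of letting the entries of $L^{-1}$ act on $z$ by $\triangleright$, so it is a matrix over $\mathcal Z$. We have
$$\Gamma(z)\,Lu=Lu\,\Gamma(\theta(z)).\tag{2.5}$$
Indeed, pair the last legs of $L^{-1}\Gamma(z)Lu$ and of $u\,\Gamma(\theta(z))$ with $A\in\mathcal U$. The results are $R^{-1}\Delta^{\rm op}(A)$ and $\Delta(A)R^{-1}$, with the first leg acting on $V$ and the second on $z$. These are equal.

We now bring in the real form. Give $\mathcal U^{\rm ev}$ the involution
$$E_i^\dagger=Y_i,\qquad z_\omega^\dagger=x_0(\omega)^{-2}z_\omega.$$
Since $x_0^2$ is trivial on $Q$, this differs from $*$ by an automorphism which commutes with $\triangleright$. So $\mathcal Z$ is stable under $\dagger$, and $\Gamma$ respects $\dagger$. From now on $\mathcal Z$ carries this involution.

For $x\in\mathcal X$ let $\mathcal U_x$ be the $*$-algebra defined like $\mathcal U$, except that
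$$[E_i,F_i]=\frac{K_i^{-1}-x(\alpha_i)K_i}{q_i^{-1}-q_i}.\tag{2.6}$$
Choose $s\in T$ with $s^2=x$. Then $E_i\mapsto E_i$, $Y_i\mapsto Y_i$, $K_\omega\mapsto s(\omega)^{-1}K_\omega$ defines an algebra isomorphism $\mathcal U\to\mathcal U_x$. Its restriction $\pi_x$ to $\mathcal Z$ does not depend on $s$ and carries $\dagger$ to $*$. We also write $L$ for the matrix over $\mathcal U_x$ given by the same expression in the $K_\omega$ and $Y_i$. The isomorphism sends $L$ to $sL$ and $L^*$ to $L^*s$. Therefore
$$\pi_x(Z)=L^*xL,\qquad\pi_x(\theta(z))=L^{-1}\pi_x(z)L.\tag{2.7}$$

Let $\rho_x$ be half the sum of the positive roots which are compact for $x$. Note that
$$s_ix=x\ \text{ if }x(\alpha_i)=1,\qquad s_i\rho_x=\rho_{s_ix}\ \text{ if }x(\alpha_i)=-1.\tag{2.8}$$
Let $V_x$ be the simple $\mathcal U_x$-module with highest weight $\Lambda_x:=\rho_x-\rho$ and highest weight vector $v_x$. It has a unique invariant Hermitian form with $\langle v_x,v_x\rangle=1$, and this form is non-degenerate.

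**Proposition 2.1.** *The form on $V_x$ is positive definite.*

The proof is in Appendix A. Let $H_x$ be the completion of $V_x$. In a representation of $\mathcal Z$, we say that a vector $\zeta$ is *of type* $y\in\mathcal X$ if, for all dominant $\lambda$ and all $i$,
$$z_\lambda\zeta=y(\lambda)\,q^{-2(\lambda,\Lambda_y)}\zeta,\qquad z_{\varpi_i}E_i\,\zeta=0.$$

**Proposition 2.2.** *The $\pi_x$ are bounded, irreducible and mutually inequivalent $*$-representations of $\mathcal Z$ on the $H_x$. If $\zeta$ is of type $y$ in a bounded $*$-representation, then there is a unique intertwiner $\iota_\zeta$ on $H_y$ with $\iota_\zeta v_y=\zeta$. It satisfies $\iota_{\zeta'}^*\iota_\zeta=\langle\zeta,\zeta'\rangle$.*

*Proof.* By (2.3), the quantum trace of $Z^\dagger Z$ is invariant under $\triangleright$. Hence it is central and acts on $V_x$ as a scalar. It is a combination of the $Z_{ab}^\dagger Z_{ab}$ with positive coefficients, so all entries $Z_{ab}$ are bounded.

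The cyclic vector $v_x$ spans the eigenspace of $|z_\rho|$ for its largest eigenvalue, and the phases of the $z_\lambda$ on it determine $x$. This gives irreducibility and inequivalence.

If $\zeta\ne0$ is of type $y$, then $\mathcal Z\zeta$ is spanned by joint eigenvectors of the $z_\lambda$ with eigenvalues $y(\lambda)q^{-2(\lambda,\mu)}$, $\mu\in\Lambda_y+Q$. So the action extends to $\mathcal U_y$. We obtain a unitary highest weight module, which must be $V_y$. The last formula follows from Schur's lemma. $\square$

## 3. Decomposition of tensor products

If $X$ is a $*$-representation of $\mathcal O$ on a Hilbert space, then $\mathcal Z$ acts on $H_x\otimes X$ through $\Gamma$. We first study this in rank one, without using Proposition 2.1. Until the end of the proof of Lemma 3.1 we fix $i$ and write $q$ for $q_i$.

An *$i$-string* in $V_x$ is a sequence $v_0,v_1,\dots$ such that $v_0$ is a weight vector killed by $E_i$, the vector $v_n$ is a positive multiple of $Y_i^nv_0$, and $\langle v_n,v_n\rangle=\langle v_0,v_0\rangle=\pm1$. If $v_0$ has weight $\mu$, put
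$$\ell:=\langle\mu,\alpha_i^\vee\rangle,\qquad r:=x(\alpha_i)q^{2\ell},\qquad\gamma_n:=\bigl((1-q^{2n+2})(1-rq^{-2n})\bigr)^{1/2}.$$
From (2.6) we find
$$Y_iv_n=\frac{q^{1/2-n}\gamma_n}{1-q^2}\,v_{n+1}.\tag{3.1}$$
If $\alpha_i$ is non-compact, then $r<0$ and the string is infinite. If $\alpha_i$ is compact, we only consider $\ell\in\mathbb N$, and the string ends with $v_\ell$. Let $\mathcal S$ be the Hilbert space with orthonormal basis $(v_n)$.

Take the top left $2\times2$ block of $Z$ for the module with highest weight $\varpi_i$, and divide it by the eigenvalue of $z_{\varpi_i}$ on $v_0$. By (2.7) and (3.1), the resulting matrix $Z'$ acts on $\mathcal S$ by
$$Z'_{11}v_n=q^{2n}v_n,\quad Z'_{12}v_n=q^{n+1}\gamma_nv_{n+1},\quad Z'_{21}=Z_{12}'^*,\quad Z'_{22}v_n=(1+rq^2-q^{2n+2})v_n.$$
On $\mathcal S\otimes X_i$ the same block acts as $Z'':=u^*Z'u$, where $u$ is the $2\times2$ matrix of quantum $SU(2)$. We say that $v_n\otimes e_m$ has *charge* $m-n$. A vector $\xi$ is *primitive with eigenvalue* $\kappa$ if $Z''_{11}\xi=\kappa\xi$ and $Z''_{21}\xi=0$.

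**Lemma 3.1.** *Non-zero primitive vectors occur only in the following cases, and in each of them there is a one-dimensional space for every charge $k$ listed:*

- *$\alpha_i$ compact, $\kappa=1$, $k\ge-\ell$;*
- *$\alpha_i$ non-compact, $\kappa=1$, $k\in\mathbb Z$;*
- *$\alpha_i$ non-compact, $\kappa=rq^2$, $k\le0$.*

*A primitive vector $\sum_n\xi_n\,v_n\otimes e_{n+k}$ has $\xi_n=O(q^{Cn})$ for every $C$. The primitive vectors generate $\mathcal S\otimes X_i$ under the entries of $Z''$.*

*Proof.* The entries of $Z''$ are homogeneous for the charge, so we may fix $k$. Since $u$ is unitary, $\xi$ is primitive if and only if the column $(u_{11}\xi,u_{21}\xi)$ is an eigenvector of $Z'$ with eigenvalue $\kappa$.

On the span of the columns $(v_{n+1},0)$ and $(0,v_n)$, the operator $Z'$ has trace $1+rq^2$ and determinant $rq^2$. The remaining columns are $(v_0,0)$ and, for a finite string, $(0,v_\ell)$. They have eigenvalue 1. So $\kappa\in\{1,rq^2\}$. With $m=n+k\ge0$, the condition on each of the two-dimensional spaces reads
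$$(\kappa-q^{2n+2})(1-q^{2m+2})^{1/2}\,\xi_{n+1}=q^{n+m+1}\gamma_n\,\xi_n.\tag{3.2}$$
For $\kappa=1$ there is no further condition. For $\kappa=rq^2$ the remaining columns must not occur, which means that $k\le0$ and that the string is infinite. For an infinite string, (3.2) gives $\xi_{n+1}/\xi_n=O(q^n)$, which proves the estimate.

Next we show that $Z''_{11}$ is diagonalizable and injective. For a finite string this is clear, since $Z'$ is positive definite and each charge occurs with finite multiplicity. For an infinite string, $Z''_{11}$ acts on the vectors of charge $k$ as a Jacobi matrix with off-diagonal entries $a_n\sim\text{const.}\,q^n$, all non-zero, and diagonal entries $O(q^{2n})$. This matrix is compact. A null vector satisfies
$$|\xi_{n-1}|\le\vartheta\max(|\xi_n|,|\xi_{n+1}|)$$
for some $\vartheta<1$ and all large $n$. If it is bounded, it therefore vanishes for large $n$, and then for all $n$.

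Suppose that the subspace generated by the primitive vectors has a non-zero orthogonal complement. In it, choose an eigenvector of $Z''_{11}$ whose eigenvalue exceeds, in absolute value, $q^2$ times the norm of $Z''_{11}$ on this complement. Since $Z''_{21}$ multiplies eigenvalues by $q^{-2}$, the vector is primitive. This is a contradiction. $\square$

Let $\mathcal F_{xy}(X)$ be the Hilbert space of vectors of type $y$ in $H_x\otimes X$, and put $\mathcal F(X):=\bigoplus_{x,y}\mathcal F_{xy}(X)$. By Proposition 2.2 there are isometries
$$\bigoplus_y\mathcal F_{xy}(X)\otimes H_y\to H_x\otimes X,\qquad\zeta\otimes\eta\mapsto\iota_\zeta\eta.\tag{3.3}$$
Call $X$ *admissible* if they are all onto. Direct sums and subrepresentations of admissible representations are admissible. If $X$ and $X'$ are admissible, then so is $X\otimes X'$, and $\zeta\otimes\zeta'\mapsto(\iota_\zeta\otimes1)\zeta'$ gives an identification
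$$\mathcal F_{xy}(X\otimes X')=\bigoplus_{x'}\mathcal F_{xx'}(X)\otimes\mathcal F_{x'y}(X').\tag{3.4}$$
It is associative, and natural with respect to intertwiners.

**Proposition 3.2.** *The $X_i$ and all normal representations of $M_c$ are admissible. The non-zero spaces $\mathcal F_{xy}(X_i)$ are*
$$\begin{aligned}&\mathcal F_{xx}(X_i)\cong\ell^2(\mathbb N)&&\text{if }x(\alpha_i)=1,\\&\mathcal F_{xx}(X_i)\cong\ell^2(\mathbb Z),\quad\mathcal F_{x,s_ix}(X_i)\cong\ell^2(\mathbb N)&&\text{if }x(\alpha_i)=-1,\end{aligned}\tag{3.5}$$
*with bases given by (3.2) for the string through $v_x$.*

*Proof.* Let $\mathcal S\subset H_x$ come from the $i$-string through $v_x$. For $l\ne i$, the element $z_{\varpi_l}$ acts on $H_x\otimes X_i$ as $z_{\varpi_l}\otimes1$. On $\mathcal S\otimes X_i$ it is a scalar of the largest possible absolute value, so $z_{\varpi_l}E_l$ kills this subspace. Hence primitive vectors with $\kappa=1$ are of type $x$.

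For $\kappa=rq_i^2=-q_i^{2\ell+2}$, the eigenvalue of $z_\lambda$ acquires the factor $\kappa^{\langle\lambda,\alpha_i^\vee\rangle}$. This replaces $x$ by $s_ix$ and $\Lambda_x+\rho$ by $s_i(\Lambda_x+\rho)$. By (2.8), these vectors are of type $s_ix$.

By (2.4), the subspace $\mathcal S\otimes X_i$ generates $H_x\otimes X_i$. So Lemma 3.1 shows that $X_i$ is admissible, and it gives (3.5).

In the same way $L^2(T)$ is admissible, with $\mathcal F_{xx}(L^2(T))=v_x\otimes L^2(T)$ and the other spaces zero. Hence $\mathcal R$ is admissible. Every normal representation of $M_c$ is contained in a multiple of $\mathcal R$. $\square$

We now have $\mathcal F(\mathcal R)=\mathcal F(X_0)\otimes L^2(T)$. By (3.4) and (3.5), the space $\mathcal F(X_0)$ is an explicit finite sum of spaces $\ell^2(\mathbb N^k\times\mathbb Z^{N-k})$. Put
$$M:=B(\mathcal F(X_0))\bar\otimes L^\infty(T).\tag{3.6}$$
Let $p_x,p'_y\in M$ be the projections onto $\bigoplus_y\mathcal F_{xy}$ and onto $\bigoplus_x\mathcal F_{xy}$, respectively.

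Intertwiners between multiples of $\mathcal R$ are matrices over $L^\infty(T)$, so the maps which they induce on the spaces $\mathcal F$ commute with $M$. Therefore $M$ acts normally on $\mathcal F(X)$ for every normal representation $X$ of $M_c$, naturally in $X$.

For $m\in M$, let $\Delta(m)$ be the action of $m$ on $\mathcal F(\mathcal R\otimes\mathcal R)\subset\mathcal F(\mathcal R)\otimes\mathcal F(\mathcal R)$, extended by zero. By naturality it commutes with $L^\infty(T)\bar\otimes L^\infty(T)$, so it belongs to $M\bar\otimes M$. Thus $\Delta$ is a normal $*$-homomorphism. It is injective because $\mathcal R\otimes\mathcal R$ is a faithful representation of $M_c$.

For all normal $X,X'$, naturality shows that $m$ acts on $\mathcal F(X\otimes X')$ as $\Delta(m)$. Applying this to $\mathcal R\otimes\mathcal R\otimes\mathcal R$ in two ways, we see that $\Delta$ is coassociative. Finally, (3.4) gives
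$$\Delta(1)=\sum_xp'_x\otimes p_x,\qquad\Delta(p_x)=(p_x\otimes1)\Delta(1),\qquad\Delta(p'_y)=(1\otimes p'_y)\Delta(1).\tag{3.7}$$

## 4. A $q$-analogue of the coordinate functions

Suppose, for $q=1$, that $L,L'$ are triangular, that $u$ is unitary and that $u^*L^*xLu=L'^*yL'$. Then $t:=LuL'^{-1}$ belongs to $G_{xy}$. We will make sense of this formula for $0<q<1$.

Call a vector in $H_x\otimes X$ *smooth* if it lies in the domain of every power of $K_\rho\otimes1$. These powers define a Fréchet topology on the smooth vectors. Every element of $\mathcal U_x$ is a sum of terms $\pi_x(z)K_\omega$, with $z\in\mathcal Z$ a weight vector. Hence $\mathcal U_x\otimes\mathcal O$ acts continuously on the smooth vectors. Let $\mathcal F^\infty_{xy}(X)$ be the space of smooth vectors of type $y$.

**Proposition 4.1.** *There is a unique $*$-representation of $\mathcal O_q(G_{xy})$ on the inner product space $\mathcal F^\infty_{xy}(X)$ such that*
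$$\sum_c(L_{ac}\otimes u_{cb})\,\iota_\zeta\eta=\sum_c\iota_{t_{ac}\zeta}\,L_{cb}\eta\qquad(\zeta\in\mathcal F^\infty_{xy}(X),\ \eta\in V_y).\tag{4.1}$$
*It is natural in $X$.*

*Proof.* Since $V_y=\mathcal Zv_y$, the vectors in $\iota_\zeta V_y$ are smooth. So the entries of the matrix $\Phi:=Lu\,\iota_\zeta L^{-1}$ are well-defined maps from $V_y$ to the smooth vectors of $H_x\otimes X$. By (2.5) and (2.7),
$$\Gamma(z)\Phi=Lu\,\Gamma(\theta(z))\,\iota_\zeta L^{-1}=Lu\,\iota_\zeta\,\pi_y(\theta(z))L^{-1}=\Phi\,\pi_y(z).$$
Hence $t_{ab}\zeta:=\Phi_{ab}v_y$ is smooth of type $y$, and $\Phi_{ab}=\iota_{t_{ab}\zeta}$. This gives (4.1), which determines $t$ because $L$ is invertible. Naturality in $X$ and in $V$ is clear.

Under (3.3), formula (4.1) reads $Lu=tL'$ on $V\otimes\mathcal F^\infty_{xy}(X)\otimes V_y$. Here $L'$ is the matrix $L$ acting on $V_y$, so its entries commute with those of $t$. The matrices $Lu$ and $L'$ for a tensor product of two modules are the products of the matrices for the factors. The same then holds for $t$. So $t$ defines a representation of the algebra $\mathcal O$.

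By (2.3) and (2.7), both $(Lu)^*x(Lu)$ and $L'^*yL'$ express the action of $Z$ on this space. Therefore
$$\langle x\,tL'\Xi,\,tL'\Xi'\rangle=\langle yL'\Xi,\,L'\Xi'\rangle$$
for all $\Xi,\Xi'$ in it. As $L'$ and $t$ are invertible, the formal adjoint of $t$ is $yt^{-1}x^{-1}$. This is (1.3). $\square$

**Proposition 4.2.** *Let $X,X'$ be admissible. Under (3.4), the algebraic tensor product $\mathcal F^\infty_{xx'}(X)\otimes\mathcal F^\infty_{x'y}(X')$ is contained in $\mathcal F^\infty_{xy}(X\otimes X')$, and $t_{ab}$ acts on it as $\sum_ct_{ac}\otimes t_{cb}$.*

*Proof.* Since $\sum_bS^{-1}(u_{be})u_{cb}=\delta_{ce}$, formula (4.1) gives
$$(L_{ae}\otimes1)\,\iota_\zeta\eta=\sum_{b,c}\bigl(1\otimes S^{-1}(u_{be})\bigr)\,\iota_{t_{ac}\zeta}\,L_{cb}\eta.$$
The operators $1\otimes S^{-1}(u_{be})$ are bounded and commute with $\mathcal U_x\otimes1$, and $K_\rho$ is an entry of some $L$. By iteration we find for each $n$ an $n'$ such that
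$$\|(K_\rho^n\otimes1)\iota_\zeta\eta\|\le\text{const.}\,\|K_\rho^{n'}\eta\|\qquad(\eta\in V_{x'}).$$
So $\iota_\zeta\otimes1$ maps the smooth vectors of $H_{x'}\otimes X'$ continuously to those of $H_x\otimes X\otimes X'$, and (4.1) extends to these vectors. This proves the inclusion. Applying (4.1) first for $X$ and then for $X'$ gives the formula for $t_{ab}$. $\square$

By Lemma 3.1, the space $\mathcal F^\infty_{xy}(X_i)$ is dense in $\mathcal F_{xy}(X_i)$. All vectors of $v_x\otimes L^2(T)$ are smooth, and (4.1) shows that $t$ acts on them as $u$. Hence, by Proposition 4.2,
$$\mathcal D_{xy}:=\mathcal F^\infty_{xy}(\mathcal R)$$
is dense in $\mathcal F_{xy}(\mathcal R)$. The same holds with $X_0$ in place of $\mathcal R$.

Let $t_\lambda$ be the corner entry corresponding to $u_\lambda$. Since $L$ is triangular, (4.1) gives
$$t_\lambda\zeta=q^{(\lambda,\Lambda_y)}\,(K_{-w_0\lambda}\otimes u_\lambda)\,\zeta\qquad(\zeta\in\mathcal F^\infty_{xy}(X)).\tag{4.2}$$

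**Proposition 4.3.** *If $\mathcal D_{xy}\ne0$, then $\mathcal O_q(G_{xy})$ acts faithfully on it.*

*Proof.* Let $I$ be the annihilator of the algebraic tensor product $\mathcal F^\infty_{xy}(X_0)\otimes L^2(T)\subset\mathcal D_{xy}$. By (4.2), all $t_\lambda$ and $t_\lambda^*$ are injective on this space.

The ideal $I$ is stable under right translations by $T$, so it is graded by the column weight. As $t_\lambda$ is injective, $I$ is also stable under the automorphisms occurring in (2.1). So it is graded by the row weight as well.

The algebra $\mathcal O$ is Noetherian, and each of its non-zero bigraded prime ideals contains some $u_\lambda$ or $u_\lambda^*$ (see [12, Ch. 9, 10]). The ideal $I$ contains a product of its minimal primes, which are bigraded. If $I$ were non-zero, it would thus contain a product of elements $t_\lambda$ and $t_\lambda^*$. This is impossible. $\square$

## 5. Orthogonality relations and the Haar weight

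Put $H:=\bigoplus_xH_x$ and $\mathcal B:=\bigoplus_xB(H_x)$. By Proposition 2.2, the image of $\mathcal Z$ is weakly dense in $\mathcal B$. For admissible $X$, (3.3) extends the action of $\mathcal Z$ on $H\otimes X$ to a normal representation $\Gamma_X$ of $\mathcal B$.

**Lemma 5.1.** *There are constants $c_x>0$ such that $D:=\bigoplus_xc_xK_{-2\rho}$ has trace 1 and the state $\psi:=\operatorname{Tr}(D\,\cdot)$ on $\mathcal B$ satisfies $(\psi\otimes{\rm id})\Gamma_X=\psi(\cdot)1$.*

*Proof.* For $z\in\mathcal Z$, the element $({\rm id}\otimes h)\Gamma(z)$ is invariant. So it acts on $H_x$ as a scalar $\psi(z)$, and it acts on $H_x\otimes X_i$ as the same scalar. By (3.5) and (2.8), this scalar does not depend on $x$.

Invariance of $h$ gives invariance of $\psi$. The functional $\psi$ extends to the normal state $\langle({\rm id}\otimes h)\Gamma_{\mathcal R}(\cdot)v_x,v_x\rangle$ on $\mathcal B$. Let $D$ be its density. By invariance under $T$, it preserves the weight spaces.

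Applying $\psi(E_i\triangleright z)=0$ to $z=z_\rho z'z_\rho$, with $z'\in\mathcal Z$, gives
$$\psi\bigl((E_iz_\rho)z'z_\rho\bigr)=q_i^{-2}\,\psi\bigl(z_\rho z'(z_\rho E_i)\bigr).$$
By weak density, $DE_i=q_i^{-2}E_iD$ on $V_x$. So the Hermitian operator $K_{2\rho}D$ commutes with $\mathcal U_x$, and it is a scalar $c_x\ge0$ on $V_x$.

If $c_x=0$, then faithfulness of $h$ gives $\mathcal F_{xx}(\mathcal R)=0$. This contradicts (3.4) and (3.5). $\square$

Choose an orthonormal basis $(e_a)$ of $H$ consisting of weight vectors, with $e_a\in H_{x(a)}$ and $De_a=d_ae_a$. Write the inverse of (3.3) as
$$C(e_a\otimes\xi)=\sum_bC_{ab}\xi\otimes e_b,\qquad C_{ab}=C^X_{ab}\colon X\to\mathcal F_{x(a)x(b)}(X).$$
These coefficients are natural in $X$, and (3.4) gives
$$C^{X\otimes X'}_{ab}=\sum_cC^X_{ac}\otimes C^{X'}_{cb}.\tag{5.1}$$
Unitarity of $C$ means that
$$\sum_bC_{a'b}^*C_{ab}=\delta_{aa'},\qquad\sum_aC_{ab}C_{ab'}^*=\delta_{bb'}\,p'_{x(b)}.\tag{5.2}$$
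There is a second pair of relations, in which the two indices change roles.

**Proposition 5.2.** *The coefficients $\tilde C_{ab}:=(d_a/d_b)^{1/2}C_{ab}$ satisfy*
$$\sum_a\tilde C_{ab'}^*\tilde C_{ab}=\delta_{bb'},\qquad\sum_b\tilde C_{ab}\tilde C_{a'b}^*=\delta_{aa'}\,p_{x(a)}.\tag{5.3}$$

*Proof.* The first relation is Lemma 5.1 applied to matrix units. It says that
$$\tilde C\colon H\otimes X\to\bigoplus_{x,y}H_x\otimes\mathcal F_{xy}(X),\qquad e_b\otimes\xi\mapsto\sum_ae_a\otimes\tilde C_{ab}\xi,$$
is an isometry. The second relation says that $\tilde C$ is onto.

Put $\Omega:=\sum_ad_a^{1/2}e_a\otimes e_a$. By (2.4), the vectors $(1\otimes\Gamma(z))(\Omega\otimes\xi)$, with $z\in\mathcal Z$ and $\xi\in X$, span a dense subspace of $\bigoplus_xH_x\otimes H_x\otimes X$. Their images under $1\otimes C$ are
$$\sum_bd_b^{1/2}\,\tilde C(e_b\otimes\xi)\otimes ze_b.$$
So these vectors span a dense subspace of $\bigoplus_{x,y}H_x\otimes\mathcal F_{xy}(X)\otimes H_y$. They lie in $(\operatorname{ran}\tilde C)\otimes H$, so $\tilde C$ is onto. $\square$

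We now define the Haar weight. Let $z\in\mathcal Z$ have weight $\nu$. Then $\Gamma(z)$ is a sum of terms $z'\otimes u_{\mu\nu}$ with $z'$ of weight $\mu$. By (2.1) and (2.2), conjugation by $(D^{-1}\otimes d)^{is}$ on $H\otimes X_0$ multiplies such a term by
$$q^{2is(\rho,\mu)}\,q^{-2is(\rho,\mu+\nu)}=q^{-2is(\rho,\nu)}.$$
This is also the factor by which conjugation with $D^{is}$ multiplies $z$. Hence $(D^{-1}\otimes d)^{is}$ preserves each $\mathcal F_{xy}(X_0)$, and there is an injective positive self-adjoint operator $\delta$ on $\mathcal F(X_0)$, commuting with the $p_x$ and $p'_y$, such that
$$C\,(D^{-1}\otimes d)=(\delta\otimes D)\,C.\tag{5.4}$$
Put
$$\varphi:=\operatorname{Tr}(\delta\,\cdot)\otimes\textstyle\int_T.\tag{5.5}$$
This is a normal semifinite faithful weight on $M$.

By (5.4), the operator $C_{ab}$ maps eigenvectors of $d$ to eigenvectors of $\delta$, and it divides the eigenvalue by $d_ad_b$. So we can compute the trace in (5.5) by means of the second relation in (5.2). Let $J$ be any set of indices which contains exactly one index $b$ for each value of $x(b)$. Then
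$$\varphi(m)=\sum_{b\in J}\sum_a\frac{h(C_{ab}^*\,m\,C_{ab})}{d_ad_b}\qquad(m\in M,\ m\ge0),\tag{5.6}$$
where $C_{ab}=C^{\mathcal R}_{ab}$. Here $C_{a'b}^*mC_{ab}$ belongs to $M_c$ by naturality. Using (5.3) instead, we get
$$\varphi(m)=\sum_{a\in J}\sum_b\frac{h(\tilde C_{ab}^*\,m\,\tilde C_{ab})}{d_ad_b}.\tag{5.7}$$

**Theorem 5.3.** *Let $G$ be a simply connected complex semisimple group, let $x_0\in T$ have central square, and let $0<q<1$.*

*(a) The map $\Delta\colon M\to M\bar\otimes M$ is an injective, coassociative, normal $*$-homomorphism which satisfies (3.7).*

*(b) For $m\ge0$ with $\varphi(m)<\infty$ we have*
$$({\rm id}\otimes\varphi)\Delta(m)=\sum_x\varphi(p_xmp_x)\,p_x,\qquad(\varphi\otimes{\rm id})\Delta(m)=\sum_y\varphi(p'_ymp'_y)\,p'_y.\tag{5.8}$$
*Thus $(M,\Delta)$ is a measured quantum groupoid with base $\mathbb C^{\mathcal X}$.*

*(c) For all $x,y\in\mathcal X$, the dense subspace $\mathcal D_{xy}$ of $p_xp'_y\mathcal F(\mathcal R)$ carries a faithful $*$-representation of $\mathcal O_q(G_{xy})$. The operators $t_{ab}$ on $\mathcal D:=\bigoplus\mathcal D_{xy}$ have closures $\bar t_{ab}$ affiliated with $M$, and*
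$$\Delta(\bar t_{ab})\supset\sum_ct_{ac}\otimes t_{cb}\quad\text{on }\Delta(1)(\mathcal D\otimes\mathcal D).\tag{5.9}$$

*(d) On $\mathcal F_{xy}(X_0)$, the density $\delta$ of the Haar weight is a positive multiple of $|\bar t_\rho|^2$. If $x_0$ is not central, then $\varphi(p_xp'_y)=\infty$ for all $x,y$.*

*Proof.* Part (a) was shown in §3.

(b) Let $\zeta\in\mathcal F(\mathcal R)$, with vector functional $\omega_\zeta$, and put $m':=(\omega_\zeta\otimes{\rm id})\Delta(m)$. Fix $b\in J$. By (5.1) and (5.2), for $\eta\in\mathcal R$,
$$\Delta(1)(\zeta\otimes C_{cb}\eta)=\sum_aC^{\mathcal R\otimes\mathcal R}_{ab}\,(C_{ac}^*\zeta\otimes\eta).$$
By naturality, $(C^{\mathcal R\otimes\mathcal R}_{a'b})^*\Delta(m)\,C^{\mathcal R\otimes\mathcal R}_{ab}$ is the image of $C_{a'b}^*mC_{ab}$ under the comultiplication of $M_c$.

The numbers $A_{a'a}:=h(C_{a'b}^*mC_{ab})$ form a bounded positive matrix. Write $A_{a'a}=\sum_k\overline{f^k_{a'}}f^k_a$. By (5.6) and the hypothesis on $m$, the sum $\sum_{k,a}|f^k_a|^2/d_a$ is finite. Invariance of $h$ now gives
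$$h(C_{cb}^*\,m'\,C_{cb})=\sum_k\Bigl\|\sum_af^k_a\,C_{ac}^*\zeta\Bigr\|^2.$$
Divide by $d_c$ and sum over $c$. Since $\tilde C$ is unitary, we obtain
$$\sum_c\frac{h(C_{cb}^*m'C_{cb})}{d_c}=\sum_k\Bigl\|\tilde C^*\sum_ad_a^{-1/2}f^k_a\,e_a\otimes p_{x(a)}\zeta\Bigr\|^2=\sum_a\frac{A_{aa}}{d_a}\,\|p_{x(a)}\zeta\|^2.$$
Now divide by $d_b$, sum over $b\in J$, and use (5.6) on both sides. The result is
$$\varphi(m')=\sum_x\varphi(p_xmp_x)\,\|p_x\zeta\|^2,$$
which is the first formula in (5.8).

The $\tilde C_{ab}$ also satisfy (5.1), and $C_{ab}=(d_b/d_a)^{1/2}\tilde C_{ab}$. So the same argument, with (5.3) and (5.7) in place of (5.2) and (5.6) and with the two tensor factors exchanged, gives the second formula.

The right-hand sides of (5.8) are the left and right invariant operator-valued weights required in [10]. Composed with counting measure on $\mathcal X$, both give $\varphi$. So the two modular groups coincide, and in particular they commute.

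(d) By (4.2) and (5.4), the operator $t_\rho$ is a non-zero multiple of $\delta^{1/2}$ on $\mathcal F^\infty_{xy}(X_0)$. This dense subspace is invariant under the unitaries $\delta^{is}$, so it is a core for $\delta^{1/2}$.

The construction of $\psi$ shows that $h(C_{ab}^*C_{ab})=d_b$. So (5.6) gives
$$\varphi(p_xp'_y)=\sum_{x(a)=x}d_a^{-1}>0.$$
If $x_0$ is not central, then some simple root is non-compact for $x$. Then $H_x$ is infinite-dimensional, and the sum diverges.

(c) The last formula shows that $\mathcal D_{xy}\neq0$, so Propositions 4.1 and 4.3 give the first assertion. The $t_{ab}$ have densely defined adjoints. By naturality they commute with the unitaries of $M'=L^\infty(T)$. So their closures are affiliated with $M$.

Embed $\mathcal R\otimes\mathcal R$ in a multiple of $\mathcal R$. By naturality, the components of a vector in $\mathcal F^\infty_{xy}(\mathcal R\otimes\mathcal R)$ belong to $\mathcal D$, and $t_{ab}$ acts componentwise. Hence $\Delta(\bar t_{ab})$ extends the action of $t_{ab}$ on $\mathcal F^\infty_{xy}(\mathcal R\otimes\mathcal R)$. Now (5.9) follows from Proposition 4.2. $\square$

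**Remark 5.4.** By (3.4) and (3.5), the space $\mathcal F_{xx}(X)\otimes\mathcal F_{xx}(X')$ is in general only a part of $\mathcal F_{xx}(X\otimes X')$. The other summands involve the sets $G_{xy}$ with $y\ne x$. For this reason Theorem 5.3 does not conflict with the negative result in [24].

**Remark 5.5.** The limit case $r=0$ of the matrix $Z'$ in §3 describes the standard Podleś sphere. De Commer [3] derived the quantum group of plane motions from it, and in that setting the $q$-Bessel functions of (1.1) implement the comultiplication (see [6]). So, in rank one, the cases $r>0$, $r=0$ and $r<0$ belong to $SU(2)$, to the plane motions and to $SU(1,1)$.

## 6. $q$-Analogues of the Lorentz groups

Let $G=\operatorname{Spin}(2n+1,\mathbb C)$, $n\ge1$, with roots $\pm\varepsilon_k\pm\varepsilon_l$ and $\pm\varepsilon_k$. Let $\varsigma$ be its non-trivial central element. Choose $x_0\in T$ with $x_0(\varepsilon_k)=-1$ for all $k$. The compact roots are then the $\pm\varepsilon_k\pm\varepsilon_l$, so the real form is $\mathfrak{so}(2n,1)$.

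The set $\mathcal X$ consists of $x_0$ and $\varsigma x_0$, which we denote by $+$ and $-$. The union
$$\widetilde{SO}(2n,1):=G_{++}\cup G_{+-}$$
is a group, namely the inverse image in $G$ of the two-component group $SO(2n,1)$. Its quantized coordinate algebra is the Hopf $*$-algebra
$$\mathcal A:=\mathcal O_q(G_{++})\oplus\mathcal O_q(G_{+-}).$$
This is generated by the $t_{ab}$ together with the group-like element $e:=1\oplus(-1)$.

**Theorem 6.1.** *For $n\ge1$ and $0<q<1$ there is a unimodular, non-compact, locally compact quantum group $(\bar M,\bar\Delta)$ with the following properties.*

*(a) Its von Neumann algebra is $\bar M=B(\mathcal K)\bar\otimes L^\infty(T)$, where $\mathcal K:=\mathcal F_{++}(X_0)\oplus\mathcal F_{+-}(X_0)$.*

*(b) The dense subspace $\bar{\mathcal D}:=\mathcal D_{++}\oplus\mathcal D_{+-}$ of $\mathcal K\otimes L^2(T)$ carries a faithful $*$-representation of $\mathcal A$ by operators whose closures are affiliated with $\bar M$. We have*
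$$\bar\Delta(e)=e\otimes e,\qquad\bar\Delta(\bar t_{ab})\supset\sum_ct_{ac}\otimes t_{cb}\quad\text{on }\bar{\mathcal D}\otimes\bar{\mathcal D}.$$

*(c) Its left and right Haar weight is $\operatorname{Tr}(|\bar t_\rho|^2\,\cdot)\otimes\int_T$.*

*Proof.* The two points of $\mathcal X$ have the same compact roots. So $\mathcal U_+=\mathcal U_-$ and $H_+=H_-$. Moreover, $\pi_-=\pi_+\circ\sigma$, where $\sigma$ is the involutive automorphism which fixes the $E_i$ and $Y_i$ and multiplies $z_\omega$ by $\varsigma(\omega)$. This automorphism commutes with $\Gamma$. Hence $\psi\circ\sigma=\psi$, so that $c_+=c_-$. Also
$$\mathcal F_{--}(X)=\mathcal F_{++}(X),\qquad\mathcal F_{-+}(X)=\mathcal F_{+-}(X)\tag{6.1}$$
as subspaces of $H_+\otimes X$, with the same maps $\iota_\zeta$ and the same operators $t_{ab}$.

Put $\bar{\mathcal F}:=\mathcal F_{++}\oplus\mathcal F_{+-}$. By (3.4) and (6.1), the map $\zeta\otimes\zeta'\mapsto(\iota_\zeta\otimes1)\zeta'$ is an associative identification
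$$\bar{\mathcal F}(X\otimes X')=\bar{\mathcal F}(X)\otimes\bar{\mathcal F}(X'),$$
which respects the grading by $e$. So the construction after (3.6), applied to $\bar{\mathcal F}$, gives a *unital* coassociative comultiplication $\bar\Delta$ on $\bar M$, with $\bar\Delta(e)=e\otimes e$. The rest of (b) follows as in Theorem 5.3(c).

Now let $a,b$ run over a weight basis of $H_+$. Write $C^{xy}_{ab}$ for the coefficient obtained by regarding $e_a$ as a vector in $H_x$ and $e_b$ as a vector in $H_y$. Then $C^{--}_{ab}=C^{++}_{ab}$ and $C^{-+}_{ab}=C^{+-}_{ab}$. Put
$$\bar C_{ab}:=C^{++}_{ab}+C^{+-}_{ab}\colon X\to\bar{\mathcal F}(X).$$
These coefficients satisfy (5.1), (5.2) and (5.3), with the projections $p_x$ and $p'_y$ replaced by 1. Indeed, the mixed terms in the first relations of (5.2) and (5.3) vanish because the ranges are orthogonal. The mixed terms in the second relation of (5.2) vanish by its case $x(b)\ne x(b')$. Those in the second relation of (5.3) vanish by its case $x(a)\ne x(a')$, together with (6.1).

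Hence (5.6), (5.7) and the proof of Theorem 5.3(b) apply to the $\bar C_{ab}$. They show that the weight (5.5), taken on $\bar M$, is left and right invariant. So $(\bar M,\bar\Delta)$ is a unimodular locally compact quantum group in the sense of [16].

Since $c_+=c_-$, the constant in Theorem 5.3(d) is the same on both summands of $\mathcal K$, and this gives (c). The Haar weight is infinite, so the quantum group is not compact. $\square$

**Remark 6.2.** For $n=1$ we have $\mathcal K=\ell^2(\mathbb Z)\oplus\ell^2(\mathbb N)$. The construction is then the one which De Commer [2] identified with the quantum group of [13]. For $n=2$ we obtain a quantum de Sitter group.

The passage from groupoid to group used the fact that the set of compact roots is invariant under $W$. Among the non-compact simple Lie algebras considered here, this holds only for $\mathfrak{so}(2n,1)$. For the others, such as $\mathfrak{su}(2,1)$, we do not know whether the base of the groupoid can be removed.

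## Appendix A. Proof of Proposition 2.1

Let $n_x(\mu)$ be the number of negative squares of the form on the weight space of weight $\mu$ in $V_x$. Consider the formal series
$$N_x:=e^\rho\prod_{\beta>0}(1-e^{-\beta})\sum_\mu n_x(\mu)\,e^\mu.$$
Since $n_x(\Lambda_x)=0$, its exponents have the form $\rho_x-\gamma$, where $\gamma$ is a non-empty sum of positive roots. We have to show that $N_x=0$.

**Lemma A.1.** *For all $x$ and $i$ we have $s_iN_x=-x(\alpha_i)\,N_{s_ix}$.*

*Proof.* Let $\alpha_i$ be compact. Then $\langle\Lambda_x,\alpha_i^\vee\rangle=0$, so $F_iv_x=0$, and $F_i$ is locally nilpotent by the Serre relations. Hence $V_x$ is an orthogonal sum of finite $i$-strings, on each of which the form is definite. So $n_x$ is invariant under $s_i$, and $s_iN_x=-N_x$.

Let $\alpha_i$ be non-compact, and put $y:=s_ix$. Now all $\gamma_n^2$ in (3.1) are positive. Therefore every highest weight module of $\mathcal U_x$ or $\mathcal U_y$ with real highest weight is completely reducible under $E_i$, $Y_i$ and the $K_\omega$. In particular, $V_x$ is an orthogonal sum of infinite $i$-strings, each of them positive or negative. Let $m_x(\mu)$ be the number of negative strings with top weight $\mu$. Then
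$$N_x=\prod_{\beta>0,\ \beta\ne\alpha_i}(1-e^{-\beta})\sum_\mu m_x(\mu)\,e^{\mu+\rho}.$$
The product is invariant under $s_i$. By the symmetry between $x$ and $y$, it is enough to prove that
$$m_y(\mu')\le m_x(\mu)\qquad\text{if }\ \mu'+\rho=s_i(\mu+\rho).\tag{A.1}$$

Let $\mathcal E$ be the span of the vectors $\sum_n\xi_n\,v_n\otimes e_{n+k}$, where $(v_n)$ is one of the strings of $V_x$, $k\in\mathbb Z$, and $\xi_n=O(q^{Cn})$ for every $C$. The form of $V_x$ gives a Hermitian form on $\mathcal E$.

We claim that $\Gamma(\mathcal Z)$ acts on $\mathcal E$, compatibly with this form. Let $z\in\mathcal Z$ be a weight vector. Iteration of $zY_i=Y_iK_i^{-1}zK_i-F_i\triangleright z$ gives
$$zY_i^n=\sum_{l\le l_0}c_{nl}\,Y_i^{n-l}\,(F_i^l\triangleright z),$$
where $l_0$ does not depend on $n$ and the $c_{nl}$ grow at most exponentially in $n$. By (3.1), on every string $Y_i^nv_0=q_i^{-n^2}e^{O(n)}v_n$. So $z$ maps a given string into the span of finitely many strings, by weighted shifts of at most exponential growth. The $u_{\mu\nu}$ act on $X_i$ as bounded weighted shifts. This proves the claim.

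Let $\zeta\in\mathcal E$ be a non-zero primitive vector of charge 0, with $\kappa=rq_i^2$, for the string through $v_x$. Then $\langle\zeta,\zeta\rangle>0$. As in the proof of Proposition 3.2, it is of type $y$. As in the proof of Proposition 2.2, the space $\mathcal V:=\Gamma(\mathcal Z)\zeta$ is a highest weight module for $\mathcal U_y$. Its quotient by the radical of the form is $V_y$. By complete reducibility, the vectors of weight $\mu'$ in $\mathcal V$ which are killed by $E_i$ include a negative definite subspace of dimension $m_y(\mu')$.

Take such a vector and split it according to the strings of $V_x$. The entries of $Z''$ and the $\Gamma(z_\lambda)$ respect this splitting, so each component is primitive. For a non-zero component, the phase of the eigenvalue of $z_{\varpi_i}$ forces $\kappa=rq_i^2$. The absolute values of the eigenvalues of the $z_\lambda$ then force the string to have top weight $\mu$.

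The charge is determined as well. Indeed, $K_i\otimes u_{21}^2$ acts on a vector of charge $k$ as $q_i^{\ell+2k}$. By (2.1) for quantum $SU(2)$, it commutes with $\Gamma(z)$ up to the factor $q^{-(\alpha_i,\nu)}$ when $z$ has weight $\nu$. So it is a scalar on each weight space of $\mathcal V$.

By Lemma 3.1, our negative definite subspace is thus contained in an orthogonal sum of lines, at most one for each string with top weight $\mu$. The form on each line has the sign of its string. This proves (A.1). $\square$

The remaining argument is modelled on the usual proof of the Weyl–Kac character formula. By Lemma A.1 we have $wN_x=\pm N_{wx}$ for all $w\in W$. Suppose that $e^\nu$ occurs in $N_x$.

Let $\beta$ be a root which is compact for $x$, and choose $w$ such that $w\beta$ is simple. Then $N_{wx}$ changes sign under the reflection in $w\beta$, so $(\nu,\beta)\ne0$. Since $\nu\in\rho_x+Q$, the weight $\nu$ is therefore regular and integral for the system of compact roots. Hence
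$$|\nu|\ge|\rho_x|.$$

On the other hand, choose $w$ such that $w\nu$ is dominant. As $e^{w\nu}$ occurs in $N_{wx}$, we have $\rho_{wx}=w\nu+\gamma$, with $\gamma$ a non-empty sum of positive roots. So
$$|\rho_x|^2=|\rho_{wx}|^2=|\nu|^2+2(w\nu,\gamma)+|\gamma|^2>|\nu|^2.$$
This contradiction shows that $N_x=0$. $\square$
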